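\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Lyapunov exponents along geodesics]{Positive Lyapunov exponents at all energies for potentials sampled along geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger operators on the line whose potential is obtained by evaluating a function along a geodesic of a closed negatively curved manifold. The manifold is either a real-analytic surface or a locally symmetric space. We prove that for every nonconstant real-analytic function the Lyapunov exponent is positive at every energy, with no smallness, largeness or genericity assumption. More generally, we determine all real-analytic matrix functions whose transport along geodesics has a single Lyapunov exponent. The proof shows that a measurable invariant line field is meromorphic, continues it to complex velocities, and then applies an energy estimate in which the matrix function is suppressed.
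\end{abstract}

\maketitle

\section{Introduction}

\noindent{\bf Motivation.}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$ with negative sectional curvature. Let $\varphi_t$ be the geodesic flow on the unit sphere bundle $SM$, let $X$ be its generator, and let $\mu$ be the Liouville probability measure. Write $\gamma_z$ for the geodesic with initial vector $z\in SM$. A function $f:M\to\R$ defines the ergodic family of operators
\begin{equation}\label{op}
H_z=-\frac{d^2}{dt^2}+f(\gamma_z(t)),\qquad z\in SM .
\end{equation}
The \emph{Lyapunov exponent} $L(E)\ge0$ is the exponential growth rate of the transfer matrices of $H_z\psi=E\psi$, for $\mu$-almost every $z$. We are interested in the set of exceptional energies
\[
\mathcal Z_f=\{E\in\R\,;\,L(E)=0\}.
\]

For independent potentials on the lattice there are no exceptional energies, by Furstenberg's theorem \cite{Fu}. The same holds in the model of Goldsheid, Molchanov and Pastur \cite{GMP}, which is \eqref{op} with a Brownian path in place of the geodesic. Randomness alone does not guarantee this. Kotani theory \cite{Ko} only gives an exceptional set of measure zero, and exceptional energies do occur in continuum Bernoulli models \cite{DSS}. Even isolated ones can destroy dynamical localization \cite{JSS}.

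For lattice potentials generated by hyperbolic maps, the known results include
\begin{itemize}
\item positivity at small coupling, away from certain energies \cite{CS,BS};
\item positivity at large coupling over strongly expanding maps \cite{Bj};
\item the theorems of Avila, Damanik and Zhang \cite{ADZ}, valid at any coupling.
\end{itemize}
The last paper poses the problem of deciding when $\mathcal Z_f$ is discrete, finite or empty. Over a subshift of finite type with a fixed point, it shows that $\mathcal Z_f$ is discrete for nonconstant H\"older $f$, and finite if $f$ is also locally constant or satisfies a bunching condition. It shows that $\mathcal Z_f$ is empty for a residual set of $f$, and that it can be nonempty. These results do not say whether $\mathcal Z_f$ is empty for a given function.

We settle the continuous-time version of this problem for the operators \eqref{op} with analytic data, on the following class of manifolds.

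\medskip
\noindent{\bf Main results.}
Throughout the paper we assume that
\begin{equation}\label{hyp}
\begin{gathered}
(M,g)\text{ is closed, connected, real-analytic and negatively curved,}\\
\text{and either $n=2$ or $(M,g)$ is locally symmetric.}
\end{gathered}
\end{equation}

\begin{Theorem}\label{thm1}
Let $f:M\to\R$ be real-analytic and nonconstant. Then $L(E)>0$ for every $E\in\R$. The same holds for the top Lyapunov exponent if $f$ takes values in real symmetric matrices.
\end{Theorem}

Thus $\mathcal Z_{\lambda f}$ is empty for every coupling $\lambda\neq0$. It is essential that $f$ depends only on the position: the conclusion fails for suitable analytic functions on $SM$ (Remark \ref{sharp}).

Theorem \ref{thm1} follows from a deterministic form of Furstenberg's theorem. Given $\Phi:M\to\R^{m\times m}$, define a cocycle by
\[
\partial_tC(z,t)=\Phi(\gamma_z(t))\,C(z,t),\qquad C(z,0)=\id ,
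\]
and let $\lambda_+(\Phi)$ and $\lambda_-(\Phi)$ be its largest and smallest Lyapunov exponents with respect to $\mu$.

\begin{Theorem}\label{thm2}
Let $\Phi$ be real-analytic. Then $\lambda_+(\Phi)=\lambda_-(\Phi)$ if and only if, in some basis independent of $x$, the matrices $\Phi(x)$ are block upper triangular with diagonal blocks
\[
c_j(x)\id+\Sigma_j(x),\qquad \Sigma_j(x)^T=-\Sigma_j(x),
\]
where the functions $c_j$ all have the same mean over $M$.
\end{Theorem}

Criteria of this kind are classical for equations driven by diffusions \cite{AKO}. Over hyperbolic systems, nonzero exponents are known for typical cocycles \cite{BGV,Vi}. Theorem \ref{thm2} decides the question for each $\Phi$ in terms of its values.

Both theorems rest on a rigidity statement. A measurable map $q:SM\to\R P^{m-1}$ is an \emph{invariant line field} if for each $t$ one has $q(\varphi_tz)=C(z,t)q(z)$ almost everywhere.

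\begin{Theorem}\label{thm3}
Let $\Phi$ be real-analytic with $\lambda_+(\Phi)=\lambda_-(\Phi)$. Then every invariant line field is almost everywhere equal to a constant line $\ell$, and $\Phi(x)\ell\subset\ell$ for all $x\in M$.
\end{Theorem}

We do not treat merely smooth data, or general negatively curved metrics when $n\ge3$, and we make no claim about the lattice operators of \cite{ADZ}.

\medskip
\noindent{\bf Methods.}
The proof of Theorem \ref{thm3} has three steps.
\begin{enumerate}
\item[1.] \emph{Regularity}: $q$ is meromorphic near $SM$.
\item[2.] \emph{Continuation}: $q$ extends to all complex velocities $v\cosh s+iw\sinh s$ in a suitable family of planes.
\item[3.] \emph{Energy estimate}: letting $s\to\pm\infty$ shows that $q$ is independent of the velocity.
\end{enumerate}

Measurable invariant line fields of cocycles with one exponent are H\"older continuous under a bunching condition \cite{KaS}, and invariant conformal structures are H\"older continuous without it \cite{Bu}. We have no bunching, and we allow $q$ to have points of indeterminacy. Step 1 combines the invariance principle \cite{Le,AV} with a theorem on separate analyticity. In variable curvature the stable and unstable foliations are not analytic, so we prove such a theorem for families of curves (Lemma \ref{cross}). It is related to the results of Siciak \cite{Si}, Journ\'e \cite{Jo} and de la Llave \cite{dlL}, but it applies to curved leaves and needs only a set of leaves of large measure.

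On surfaces, the complex velocities in Step 2 are those of the transport twistor space \cite{BP,BLP}. Step 3 is a projective counterpart of the energy identity of Guillemin and Kazhdan \cite{GK}. Smooth solutions of the linear equation $Xu=\Phi u$ are polynomial in the velocity. This was proved for skew-Hermitian $\Phi$ in \cite{GPSU}, and in general by Paternain and Salo \cite{PS}, who absorb $\Phi$ by weighting the high vertical frequencies. Rotating the velocity by an imaginary angle is such a weighting, and it suppresses $\Phi$ here too. The linear theorem does not apply to line fields, since these only give $Xu=\Phi u+bu$ with an unknown function $b$ of both position and velocity.

\medskip
\noindent{\bf Organization of the paper.}
Section \ref{s2} fixes notation. Sections \ref{s3} and \ref{s4} carry out Step 1, and Section \ref{s5} carries out Step 2. Section \ref{s6} contains the energy estimate and the proof of Theorem \ref{thm3}. Theorems \ref{thm2} and \ref{thm1} are deduced in Section \ref{s7}.

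\section{Geometric preliminaries}\label{s2}

\noindent{\bf Frames.}
If $n=2$, let $Y$ be the orthonormal frame bundle and $K$ the Gaussian curvature. In the locally symmetric case, choose an orthonormal frame whose first two vectors span a plane of maximal sectional curvature $K<0$. Let $Y$ consist of all orthonormal frames in which the curvature tensor has the same components as in this one.

In both cases $Y$ is a principal bundle with compact group $G\subset O(n)$, and it is invariant under parallel transport. The first vector defines a submersion of $Y$ onto $SM$. The plane of the first two vectors is critical for the sectional curvature, so the curvature endomorphism of this plane preserves it. This endomorphism is therefore $-KJ$ for a fixed $J$ in the Lie algebra of $G$ with $Je_1=e_2$ and $Je_2=-e_1$.

Let $X_1,X_2$ be the standard horizontal vector fields given by $e_1,e_2$, and let $V$ be the vertical field given by $J$. Then $X_1$ is a lift of $X$, and
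\begin{equation}\label{br}
[V,X_1]=X_2,\qquad [V,X_2]=-X_1,\qquad [X_1,X_2]=KV .
\end{equation}
These fields preserve the natural probability measure $dy$ on $Y$, which projects to $\mu$.

\medskip
\noindent{\bf Complex velocities.}
Over a small complexification of $M$, the bundle $Y$ extends to a holomorphic principal $G_\C$-bundle $Y_\C$. The functions $K$ and $\Phi$ extend holomorphically, and so do the three vector fields. We denote the extended fields by $\hat X_1,\hat X_2,\hat V$. We regard
\[
T=Y\times\R
\]
as a closed real submanifold of $Y_\C$ through $(y,s)\mapsto y\exp(isJ)$. It lies over the real manifold $M$, so $\Phi$ is bounded on $T$. Each slice $Y\times\{s\}$ is a translate of $Y$ and hence maximally totally real.

Define complex vector fields on $T$ by
\[
Z=\cosh s\,X_1+i\sinh s\,X_2,\qquad D=\partial_s-iV .
\]
Since $\exp(isJ)e_1=\cosh s\,e_1+i\sinh s\,e_2$, any local holomorphic function $h$ on $Y_\C$ satisfies
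\begin{equation}\label{ZD}
Z(h|_T)=(\hat X_1h)|_T,\qquad D(h|_T)=0 .
\end{equation}
In the same way, the $(1,0)$-parts of $X_1,X_2,V,\partial_s$ along $T$ span the same space as $\hat X_1,\hat X_2,\hat V$.

\medskip
\noindent{\bf Meromorphic line fields.}
A germ of a meromorphic line field on a complex manifold is a nonzero germ $u$ of a holomorphic $\C^m$-valued function, where $u$ and $u'$ are identified if $u\wedge u'=0$. Equivalently, it is given by the ratios of the components of $u$. A \emph{meromorphic line field along a set $S$} is a continuous section over $S$ of the sheaf of such germs.

Two such sections over a connected set coincide if they have the same germ at one point. A section over a closed set extends to a neighbourhood of that set. We also use two classical theorems.
\begin{itemize}
\item (Levi, see \cite{Siu}.) Let $\Omega\subset\C^k$ be a domain and $\Omega'\subset\Omega$ a nonempty open set. A meromorphic function on
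\[
(\Omega\times\{r/2<|w|<r\})\cup(\Omega'\times\{|w|<r\})
\]
extends meromorphically to $\Omega\times\{|w|<r\}$.
\item (Kajiwara and Sakai \cite{KS}.) A meromorphic function on any domain in $\C^k$ is a quotient of two holomorphic functions on that domain.
\end{itemize}
On $Y_\C$, we say that a meromorphic line field \emph{solves the transport equation} if
\begin{equation}\label{tr}
(\hat X_1u-\Phi u)\wedge u=0 .
\end{equation}
This condition does not depend on the representative $u$.

\medskip
\noindent{\bf Stable manifolds.}
The geodesic flow is Anosov and mixing. Its weak stable and unstable foliations are $C^1$ when $n=2$ \cite{HP}, and real-analytic in the locally symmetric case.

Write $W^s(z)$ for the strong stable manifold of $z$. By the stable manifold theorem in the analytic category (see \cite{dlL}), a neighbourhood of $z$ in $W^s(z)$ has a complexification $W^s_\C(z)$ of uniform size, depending continuously on $z$. The flow is defined on it for all $t\ge0$, and
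\begin{equation}\label{contr}
\operatorname{dist}(\varphi_tz',\varphi_tz)\le c\,e^{-\kappa t}\operatorname{dist}(z',z),\qquad z'\in W^s_\C(z),
\end{equation}
with uniform constants $c,\kappa>0$. The same holds for unstable manifolds with time reversed.

\section{Holonomy invariance}\label{s3}

In this section and the next, $\Phi$ and $q$ are as in Theorem \ref{thm3}. After subtracting a constant multiple of $\id$ from $\Phi$, all exponents vanish. Then almost every $z$ satisfies
\begin{equation}\label{sub}
\log\|C(z,t)^{\pm1}\|=o(|t|),\qquad t\to\pm\infty .
\end{equation}
Replacing $q(z)$ by the essential value of $t\mapsto C(z,t)^{-1}q(\varphi_tz)$, we may assume that $q$ is defined on a flow-invariant set of full measure and is invariant there for all $t$.

Let $z$ satisfy \eqref{sub}, and let $z'$ lie in $W^s(z)$ or $W^s_\C(z)$. The matrix $B_t=C(z,t)^{-1}C(z',t)$ solves
\[
\partial_tB_t=C(z,t)^{-1}\bigl(\Phi(\varphi_tz')-\Phi(\varphi_tz)\bigr)C(z,t)\,B_t .
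\]
By \eqref{contr} and \eqref{sub} the coefficient decays exponentially. Hence $B_t$ converges exponentially fast to an invertible matrix $B(z,z')$, which is holomorphic in $z'\in W^s_\C(z)$. In particular, the forward half of \eqref{sub} holds on the whole weak stable leaf of $z$. For real points of $W^s(z)$ one has $B(z,z'')=B(z,z')B(z',z'')$.

The next lemma is a form of the invariance principle. We derive it from entropy, a point of view also taken in \cite{TY}.

\begin{Lemma}\label{inv}
For almost every $z$, one has $q(z')=B(z,z')^{-1}q(z)$ for Lebesgue almost every $z'\in W^s(z)$. The analogous statement holds on unstable manifolds.
\end{Lemma}

\begin{proof}
We use the theorem of Ledrappier and Young \cite[Theorem A and Corollary 6.1.4]{LY}. Suppose that a $C^2$ diffeomorphism of a compact manifold preserves an ergodic probability measure whose entropy is the sum of its positive exponents. Then the conditional measures on unstable manifolds have positive densities. Consequently a set of full measure contains Lebesgue almost every point of almost every unstable manifold.

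Consider the diffeomorphism $F(z,\ell)=(\varphi_1z,C(z,1)\ell)$ of $SM\times\R P^{m-1}$, and the lift $\hat\mu$ of $\mu$ to the graph of $q$. The system $(F,\hat\mu)$ is isomorphic to $(\varphi_1,\mu)$, so it has the same entropy. By \eqref{sub} it also has the same nonzero exponents. Pesin's formula for $\mu$ shows that the theorem applies to both $F$ and $F^{-1}$.

It remains to identify the stable manifold of $(z,q(z))$. A point $(z',\ell')$ belongs to it if and only if $z'\in W^s(z)$ and the lines $C(z,t)B_t\ell'$ and $C(z,t)q(z)$ approach each other exponentially. By \eqref{sub}, the second condition means that $B(z,z')\ell'=q(z)$. So the stable manifold is the smooth graph of $z'\mapsto B(z,z')^{-1}q(z)$. Almost every point of it lies on the graph of $q$, which is the claim.
\end{proof}

\section{A regularity result for invariant line fields}\label{s4}

\begin{Proposition}\label{reg}
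Every $z_0\in SM$ has a connected complex neighbourhood carrying a holomorphic function $u\not\equiv0$ with values in $\C^m$, such that $Xu=\Phi u$ and $u(z)\in q(z)\otimes\C$ for almost every real $z$.
\end{Proposition}

In the locally symmetric case we will use a theorem of Shiffman \cite{Sh}. Write $\D_r=\{\xi\in\C\,;\,|\xi|<r\}$. Let $h$ be a measurable function on $(-1,1)^k$. Suppose that on almost every segment parallel to each coordinate axis, $h$ agrees almost everywhere with a function meromorphic on $\D_2$. Then $h$ agrees almost everywhere with a function meromorphic on a complex neighbourhood of $(-1,1)^k$.

For surfaces we need the following lemma. We fix $R=10^5$ and write $w=(\xi,\eta)$ for points of $\C^2$.

\begin{Lemma}\label{cross}
Let $A_1,A_2\subset[-1,1]$ be compact sets of Lebesgue measure at least $1$. For $a\in A_1$ and $b\in A_2$, let $\alpha_a,\beta_b$ be holomorphic on $\D_{3R}$, with
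\[
\alpha_a(0)=a,\qquad \beta_b(0)=b,\qquad |\alpha_a'|,\,|\beta_b'|\le \frac1{3R}.
\]
Assume that the graphs $S_a=\{\eta=\alpha_a(\xi)\}$ are pairwise disjoint, and likewise the graphs $U_b=\{\xi=\beta_b(\eta)\}$. Let $h$ be a bounded function on the union of all these graphs which is holomorphic on each of them.

Then there is a holomorphic function $\tilde h$ on $\D_3^2$ which equals $h$ on $S_a\cap\D_3^2$ for all $a$ in a dense subset of the support of Lebesgue measure restricted to $A_1$.
\end{Lemma}

\begin{proof}
We interpolate $h$ on a grid by a Newton series. Note that $|\alpha_a|,|\beta_b|<2$.

\emph{The grid.} List the dyadic rationals of $(0,1)$ as $t_1,t_2,\dots$ in order of increasing denominator. The first $i$ of them are $(2i)^{-1}$-separated. Hence, for $k\le i$,
\[
\prod_{k'\le i,\ k'\ne k}|t_k-t_{k'}|\ge\min_{0\le r<i}\frac{r!\,(i-1-r)!}{(2i)^{i-1}}\ge\frac{(i-1)!}{(4i)^{i-1}}\ge(4e)^{-i}.
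\]
Let $a_k$ be the least number with $|A_1\cap(-\infty,a_k]|=t_k|A_1|$. These points form a dense subset of the support in the statement, and $|a_k-a_{k'}|\ge|t_k-t_{k'}|$. Define $b_l\in A_2$ in the same way, and abbreviate $\alpha_k=\alpha_{a_k}$ and $\beta_l=\beta_{b_l}$.

Since the graphs are disjoint, $\log(4/|\alpha_k-\alpha_{k'}|)$ is positive and harmonic on $\D_{3R}$. Harnack's inequality gives $|\alpha_k-\alpha_{k'}|\ge|a_k-a_{k'}|^2/4$ for $|\xi|\le R$. Therefore
\begin{equation}\label{sep}
\prod_{k'\le i,\ k'\ne k}|\alpha_k(\xi)-\alpha_{k'}(\xi)|\ge(64e^2)^{-i},\qquad|\xi|\le R .
\end{equation}
By the contraction principle, $S_{a_k}$ and $U_{b_l}$ meet in exactly one point $w_{kl}\in\D_2^2$, and the intersection is transversal.

\emph{Residues.} Put
\[
P_i=\prod_{k\le i}(\eta-\alpha_k(\xi)),\qquad Q_j=\prod_{l\le j}(\xi-\beta_l(\eta)),
\]
and define $\mathcal J_{ij}$ by $dQ_j\wedge dP_i=\mathcal J_{ij}\,d\xi\wedge d\eta$. For a bounded function $\phi$ on the union of the graphs, holomorphic on each, set
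\[
\Lambda_{ij}(\phi)=\sum_{k\le i}\sum_{l\le j}\frac{\phi(w_{kl})}{\mathcal J_{ij}(w_{kl})}.
\]
The residue theorem on each $S_{a_k}$ gives
\[
\Lambda_{ij}(\phi)=\sum_{k\le i}\frac1{2\pi\sqrt{-1}}\oint_{|\xi|=R}
\frac{\phi(\xi,\alpha_k(\xi))\,d\xi}{Q_j(\xi,\alpha_k(\xi))\prod_{k'\le i,\,k'\ne k}(\alpha_k-\alpha_{k'})(\xi)} .
\]
On the contour $|Q_j|\ge(R/2)^j$. With $c_0=128e^2$, the bound \eqref{sep} yields
\[
|\Lambda_{ij}(\phi)|\le R\,c_0^i(2/R)^j\sup|\phi| .
\]
Taking residues on the curves $U_{b_l}$ gives the same bound with $i$ and $j$ exchanged. The geometric mean of the two bounds is
\begin{equation}\label{res}
|\Lambda_{ij}(\phi)|\le R\,(2c_0/R)^{(i+j)/2}\sup|\phi| .
\end{equation}

\emph{The series.} For points $w=(\xi,\eta)$ and $w'=(\xi',\eta')$ consider the vectors
\[
p_i=\Bigl(-\frac{\alpha_i(\xi')-\alpha_i(\xi)}{\xi'-\xi},\,1\Bigr),\qquad
r_j=\Bigl(1,\,-\frac{\beta_j(\eta')-\beta_j(\eta)}{\eta'-\eta}\Bigr).
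\]
The functions $d_{ij}(w,w')=\det(r_j,p_i)$ are holomorphic and bounded by $2$. Define
\[
\tilde h(w)=\sum_{i,j\ge1}P_{i-1}(w)\,Q_{j-1}(w)\,\Lambda_{ij}\bigl(h\,d_{ij}(w,\cdot)\bigr).
\]
On $\D_3^2$ we have $|P_{i-1}Q_{j-1}|\le5^{i+j}$. Since $50c_0<R$, the series converges uniformly there by \eqref{res}.

We check that $\tilde h$ interpolates $h$. For $i,j\le N$ the definition gives
\[
\Lambda_{ij}(\phi)=\Lambda_{NN}\Bigl(\phi\,\frac{P_N}{P_i}\frac{Q_N}{Q_j}\Bigr).
\]
So the partial sum over $i,j\le N$ equals $\Lambda_{NN}(h\det(r,p))$, acting in the variable $w'$, where
\[
p=\sum_{i\le N}P_{i-1}(w)\frac{P_N}{P_i}(w')\,p_i,\qquad
r=\sum_{j\le N}Q_{j-1}(w)\frac{Q_N}{Q_j}(w')\,r_j .
\]
These vectors are Hefer decompositions of $P_N$ and $Q_N$. Indeed, telescoping gives
\[
p\cdot(w'-w)=P_N(w')-P_N(w),\qquad r\cdot(w'-w)=Q_N(w')-Q_N(w).
\]
Thus $\det(r,p)=0$ if $w$ and $w'$ are distinct common zeros of $P_N$ and $Q_N$, while $\det(r,p)=\mathcal J_{NN}(w)$ if $w=w'$. It follows that $\tilde h(w_{kl})=h(w_{kl})$ for all $k,l$.

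Each $S_{a_k}$ contains infinitely many of these points, all with $|\xi|<2$. Hence $\tilde h=h$ on $S_{a_k}\cap\D_3^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reg}]
Let $\Sigma$ be a small real-analytic transversal to the flow through $z_0$. It is enough to construct $u$ on its complexification $\Sigma_\C$, since we can then extend it by $u(\varphi_tz)=C(z,t)u(z)$ for small complex $t$. By Fubini's theorem we may choose linear coordinates on $\R^m$ so that the first coordinate is nonzero on $q(z)$ for almost every $z$.

Take analytic coordinates $(\xi,\eta)\in\R^{n-1}\times\R^{n-1}$ on $\Sigma$, centred at $z_0$. We require the $\xi$-axis to be tangent to the weak stable leaf and the $\eta$-axis to be tangent to the weak unstable leaf. Project $W^s_\C((0,a))$ to $\Sigma_\C$ along the complex flow. Near $z_0$ this gives a graph $S_a=\{\eta=\alpha_a(\xi)\}$. Unstable manifolds give graphs $U_b=\{\xi=\beta_b(\eta)\}$. After a dilation of the coordinates, for $a,b\in[-1,1]^{n-1}$ these graphs are defined over $\D_{4R}^{n-1}$ and have slope at most $1/(3R)$.

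By Lemma \ref{inv} and the composition rule for $B$, for almost every $a$ there is a line $\ell_a$ such that $q=B((0,a),\cdot)^{-1}\ell_a$ almost everywhere on $W^s((0,a))$. The right hand side is holomorphic on $W^s_\C((0,a))$. Transporting it to $\Sigma_\C$ by the cocycle, and doing the same for unstable manifolds, we obtain for almost every $a$ and $b$ holomorphic maps
\begin{equation}\label{leaf}
q^s_a:S_a\to\C P^{m-1},\qquad q^u_b:U_b\to\C P^{m-1}.
\end{equation}
They depend measurably on $a$ and $b$, and each agrees with $q$ at almost every real point of its graph.

In the locally symmetric case we can choose the coordinates so that $\alpha_a\equiv a$ and $\beta_b\equiv b$. Shiffman's theorem then applies to the affine coordinates of $q$. Clearing denominators near $z_0$ gives $u$.

From now on let $n=2$. The graphs $S_a$ are pairwise disjoint. Indeed, if $S_a$ meets $S_{a'}$, then points of the two complex stable manifolds differ by a small complex time. By \eqref{contr}, the forward orbits of $(0,a)$ and $(0,a')$ stay close forever. These two points therefore lie on the same local weak stable leaf, so $a=a'$. The same holds for the $U_b$. Also, $S_a\cap U_b$ is a single real point. Since the weak foliations are $C^1$, we have $q^s_a=q^u_b$ at this point for almost every $(a,b)$.

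\emph{Analyticity on some open set.} By Lusin's theorem there are compact sets of parameters $a$ and $b$, of positive measure, on which the maps \eqref{leaf} vary continuously for locally uniform convergence. Replace each set by the support of Lebesgue measure on it. Then $q_a^s=q^u_b$ at $S_a\cap U_b$ for all such $a$ and $b$, by continuity.

Choose density points $a_0,b_0$ of these sets. Move the origin to $S_{a_0}\cap U_{b_0}$ and relabel the graphs by their intercepts with the new axes. This relabelling is $C^1$, so $0$ is a density point of both new parameter sets. After a large dilation, both sets meet $[-1,1]$ in measure at least $1$. Moreover, over $\D_{3R}$ the corresponding maps \eqref{leaf} take values in a bounded part of one affine chart.

Lemma \ref{cross}, applied to each affine coordinate, gives a holomorphic map $\tilde q$ on $\D^2_3$. By continuity in $a$, it agrees with $q^s_a$ for a set of $a$ of positive measure. Hence, for almost every $b\in[-1,1]$, it agrees with $q^u_b$ on a subset of $U_b$ of positive length, and so on all of $U_b\cap\D_3^2$. Extending $\tilde q$ by the cocycle, we find a flow box $O\subset SM$ such that $\tilde q$ is holomorphic on a complex neighbourhood of $O$ and equals $q$ on almost every orbit segment in $O$.

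\emph{Meromorphy at $z_0$.} Return to the original coordinates. Call $S_a$ \emph{good} if $(0,a)$ has a dense forward orbit, and call $U_b$ good if $(b,0)$ has a dense backward orbit. These properties are constant on weak leaves, so almost every graph is good.

If $S_a$ is good, then by \eqref{contr} some $\varphi_t$ maps $W^s_\C((0,a))$ into a compact part of the domain of $\tilde q$. Pulling back by the cocycle gives a holomorphic map to $\C P^{m-1}$ on a neighbourhood of $S_a\cap\{|\xi|\le3R\}$. It agrees with $q$ almost everywhere near the real points of this graph. The same holds for good $U_b$.

Choose compact sets $A_1,A_2\subset[-1,1]$ of good parameters, each of measure at least $1$. Let $\mathcal K$ be the union of the corresponding graphs over $\overline\D_{3R}$. It is compact and connected. The germs just constructed at real points are determined by $q$, and they determine the germs along the whole graph. Since graphs cross only at real points, the germs agree at crossings. They also vary continuously over $\mathcal K$, because a neighbourhood of one graph contains all nearby graphs. So they define a holomorphic map from a connected neighbourhood of $\mathcal K$ to $\C P^{m-1}$.

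By the theorem of Kajiwara and Sakai, this map is represented by a holomorphic vector function $u_0\not\equiv0$. Apply Lemma \ref{cross} to the components of $u_0$. We obtain a holomorphic function $u$ on $\D_3^2$ that equals $u_0$ on a sequence of distinct graphs converging to some $S_a$ with $a\in A_1$. Hence $u=u_0$ on a neighbourhood of $S_a\cap\D_3^2$, and in particular $u\not\equiv0$.

Every good $U_b$ with $|b|\le1$ crosses $S_a$ inside $\D_3^2$. By continuation along $U_b$, the function $u$ represents the holomorphic map constructed near $U_b\cap\D_3^2$. These graphs cover almost every real point near $z_0$, so $u\in q\otimes\C$ almost everywhere there.
\end{proof}

The germs in Proposition \ref{reg} are determined by $q$, so they fit together. Pulling them back to $Y_\C$ gives a meromorphic line field along $Y\times\{0\}$ that solves \eqref{tr}.

\section{Continuation to complex velocities}\label{s5}

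\begin{Proposition}\label{cont}
A meromorphic line field $q$ along $Y\times\{0\}$ that solves the transport equation extends to a solution along all of $T$.
\end{Proposition}

\begin{proof}
We extend to $s>0$; the case $s<0$ is symmetric. Any extension still solves \eqref{tr}, by the identity theorem. Let $\sigma$ be the supremum of the numbers $\sigma'$ such that $q$ extends along $Y\times[0,\sigma')$. Compactness of $Y$ gives $\sigma>0$. Suppose that $\sigma<\infty$, and fix $p=(y,\sigma)$.

By \eqref{br}, the fields $\hat X_1,\hat X_2,\hat V$ span an integrable holomorphic distribution. Choose holomorphic coordinates $(t,w_1,w_2,w')$ centred at $p$, in which $\hat X_1=\partial_t$ and the leaf through $p$ is $\{w'=0\}$. The variable $w'$ is absent when $n=2$. Let $P\subset T$ be a small integral manifold of $X_1,X_2,V,\partial_s$ through $p$. It has real dimension $4$ and lies in $\{w'=0\}$.

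By \eqref{ZD}, the common kernel of $dw_1$ and $dw_2$ on $TP\otimes\C$ is spanned by $Z$ and $D$. Since $s\neq0$, this kernel contains no nonzero real vector. Thus $(w_1,w_2)$ are coordinates on $P$, and $Z,D$ span $T^{0,1}P$ for the resulting complex structure.

The field $\bar Z$ spans the complex tangent of the level sets of $s$. We have $[\bar Z,Z]=iK\sinh(2s)V$. Also $V=(\bar D-D)/2i$, so $\bar\partial s(V)=i/2$. It follows that
\[
\partial\bar\partial s(\bar Z,Z)=-\bar\partial s([\bar Z,Z])=\tfrac12K\sinh 2s<0 .
\]
So the side $\{s>\sigma\}$ of $P$ is strictly pseudoconvex. After a holomorphic change of $(w_1,w_2)$ we may assume that
\[
\{s\ge\sigma\}=\{\re w_1\ge\chi(\im w_1,w_2)\},
\]
where $\chi$ vanishes to second order at $0$ and has positive definite Hessian.

Let $\Psi$ be the holomorphic matrix solution of $\partial_t\Psi=\Phi\Psi$ with $\Psi|_{t=0}=\id$. By \eqref{tr}, the germs of $\Psi^{-1}q$ are independent of $t$. Along $P\cap\{s<\sigma\}$ they therefore define a meromorphic line field $q_0$ in the variables $(w_1,w_2,w')$, along the set $\{s<\sigma,\ w'=0\}$.

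For small $r$, and $\delta$ much smaller than $r^2$, this set contains the compact Hartogs figure
\[
\{|w_1|\le\delta,\ r/2\le|w_2|\le r\}\cup\{|w_1+\delta/2|\le\delta/4,\ |w_2|\le r\}.
\]
So $q_0$ is meromorphic on the product of this figure with a small ball in $w'$. By Levi's theorem it extends to the product of $\D_\delta\times\D_r$ with that ball. The set $(\D_\delta\times\D_r)\cap\{s<\sigma\}$ is connected, because each slice $w_1=\mathrm{const}$ is a disc minus a convex subset of $\D_{r/2}$. Hence the extension agrees with $q_0$ along this set.

Multiplying by $\Psi$ gives a meromorphic line field along a set $O_y\times(\sigma-\delta_y,\sigma+\delta_y)$, where $O_y$ is a connected neighbourhood of $y$. It agrees with $q$ at points of $P$ with $s<\sigma$, and hence on all of $O_y\times(\sigma-\delta_y,\sigma)$. Two such local extensions agree on their overlap, by continuation along the segments $y=\mathrm{const}$. Finitely many $O_y$ cover $Y$, so $q$ extends beyond $\sigma$. This is a contradiction.
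\end{proof}

\section{An energy estimate in negative curvature}\label{s6}

For a meromorphic line field $q$ along $T$ with local representative $u$, put $|Vq|=|Vu\wedge u|/|u|^2$. This does not depend on $u$. It is defined almost everywhere on each slice $Y\times\{s\}$, because the slice is real-analytic and maximally totally real.

\begin{Proposition}\label{energy}
If $q$ solves the transport equation along $T$, then for every $\sigma>0$,
\[
\int_{-\sigma}^{\sigma}\int_Y|K|\,|Vq|^2\,dy\,ds\le\frac{\|\Phi\|_{L^\infty(M)}^2}{\sinh2\sigma}.
\]
\end{Proposition}

\begin{proof}
Extend $q$ to a neighbourhood of $T$, and choose local representatives whose components have no common factor. They are unique up to nonvanishing factors. So they define a holomorphic line bundle $\mathcal L$ and a holomorphic section $u$ of $\mathcal L\otimes\C^m$, whose zero set has complex codimension at least $2$.

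By \eqref{tr}, each local representative satisfies $\hat X_1u-\Phi u=b_0u$ with $b_0$ holomorphic off the zero set. By the codimension condition, $b_0$ is holomorphic everywhere. Give $\mathcal L$ a Hermitian metric, and restrict its Chern connection $\nabla$ to $T$. Then \eqref{ZD} gives
\begin{equation}\label{eqs}
\nabla_{\partial_s}u=i\nabla_Vu,\qquad\nabla_Zu=\Phi u+bu,
\end{equation}
with $b$ smooth on $T$. Write $i\omega$ for the curvature of $\nabla$, so that $\omega$ is a closed real $2$-form.

For $\eps>0$ let $\rho=|u|^2+\eps$. Define a positive Hermitian form on $\mathcal L\otimes\C^m$, linear in the first argument, by
\[
\Pi(a,a')=\frac{\langle a,a'\rangle}{\rho}-\frac{\langle a,u\rangle\langle u,a'\rangle}{\rho^2},\qquad \Pi(a)=\Pi(a,a).
\]
The $2$-form $\Omega=d(\rho^{-1}\im\langle\nabla u,u\rangle)-\omega$ is smooth and closed. Differentiating, we find for real tangent vectors $A,A'$ that
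\begin{equation}\label{Om}
\Omega(A,A')=2\im\Pi(\nabla_{A'}u,\nabla_Au)-\frac{\eps}{\rho}\,\omega(A,A').
\end{equation}
We have $0<\eps/\rho\le1$, and $\eps/\rho\to0$ almost everywhere on each slice as $\eps\to0$. Thus, for fixed $\sigma$, the last term contributes $o(1)$ to every integral below.

Let $I(s)=\int_Y\Omega(X_1,X_2)\,dy$. Integrate the identity $d\Omega(\partial_s,X_1,X_2)=0$ over $Y$. Since $X_1$ and $X_2$ preserve $dy$ and commute with $\partial_s$, the relations \eqref{br} give
\[
I'(s)=\int_YK\,\Omega(V,\partial_s)\,dy .
\]
By \eqref{Om} and the first equation in \eqref{eqs}, it follows that
\begin{equation}\label{flux}
2\int_{-\sigma}^\sigma\int_Y|K|\,\Pi(\nabla_Vu)\,dy\,ds=I(-\sigma)-I(\sigma)+o(1).
\end{equation}

To estimate the right hand side, expand $Z$ and $\bar Z$ to get
\[
\Pi(\nabla_{\bar Z}u)-\Pi(\nabla_Zu)=2\sinh(2s)\im\Pi(\nabla_{X_2}u,\nabla_{X_1}u).
\]
Dropping the nonnegative term $\Pi(\nabla_{\bar Z}u)$ yields
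\[
\mp I(\pm\sigma)\le\frac1{\sinh2\sigma}\int_{Y\times\{\pm\sigma\}}\Pi(\nabla_Zu)\,dy+o(1).
\]
Finally, $\Pi(u)=\eps|u|^2/\rho^2\le\eps/\rho$. The second equation in \eqref{eqs} therefore gives
\[
\Pi(\nabla_Zu)^{1/2}\le\|\Phi\|_{L^\infty(M)}+|b|\,(\eps/\rho)^{1/2},
\]
so the unknown function $b$ disappears as $\eps\to0$. Since $\Pi(\nabla_Vu)\to|Vq|^2$ almost everywhere, Fatou's lemma in \eqref{flux} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By Propositions \ref{reg} and \ref{cont}, the line field $q$ defines a solution of the transport equation along $T$. Letting $\sigma\to\infty$ in Proposition \ref{energy} shows that $Vu\wedge u=0$ almost everywhere on $T$. By continuity this also holds on $Y\times\{0\}$.

Work on an open subset of $Y$ where some component $u_j$ is nonzero, and put $h=u/u_j$. Then
\[
Vh=0,\qquad X_1h=\Phi h-(\Phi h)_j\,h .
\]
Since $V\Phi=0$, we get $VX_1h=0$. The relations \eqref{br} now give first $X_2h=0$ and then $X_1h=0$. Thus $\Phi h$ is a multiple of $h$, so $\Phi$ preserves $q$ almost everywhere.

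It follows that the smooth curve $t\mapsto q(\varphi_tz)=C(z,t)q(z)$ is constant for almost every $z$. By ergodicity, $q$ is almost everywhere equal to one line $\ell$. By continuity, $\Phi(x)\ell\subset\ell$ for all $x$.
\end{proof}

\section{Applications}\label{s7}

\noindent{\bf Cocycles with one exponent.}
We use three facts about the action of $\mathrm{PGL}(m,\R)$ on probability measures on $\R P^{m-1}$; see \cite[\S\S3.1--3.2]{Zi}.
\begin{itemize}
\item The orbits are locally closed, so the orbit space is countably separated.
\item The stabilizer of a measure is compact, or else it has a finite index subgroup preserving a proper nonzero subspace (Furstenberg). The same alternative then holds for its Zariski closure.
\item An algebraic subgroup is the stabilizer of a line in some algebraic representation (Chevalley).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm2}]
The exponents of a block triangular cocycle are those of its diagonal blocks. A block $c\,\id+\Sigma$ with $\Sigma$ skew-symmetric has the mean of $c$ as its only exponent. This proves sufficiency.

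For necessity, take a maximal chain of subspaces invariant under all $\Phi(x)$ and pass to the successive quotients. We may then assume that the matrices $\Phi(x)$ have no common proper nonzero invariant subspace. We must show that they all have the form $c\,\id+\Sigma$, with $\Sigma$ skew-symmetric for one fixed inner product.

By averaging, the projectivized flow on $SM\times\R P^{m-1}$ has an invariant probability measure projecting to $\mu$. Its conditional measures satisfy $\nu_{\varphi_tz}=C(z,t)_*\nu_z$. By ergodicity, almost all $\nu_z$ lie in the orbit of a single measure $\nu$.

Let $H$ be the Zariski closure of the stabilizer of $\nu$. Choose a representation $\pi$ of $\mathrm{PGL}(m,\R)$ and a line $\ell_0$ with stabilizer $H$. Writing $\nu_z=h(z)_*\nu$, we obtain a well defined measurable line field $q(z)=\pi(h(z))\ell_0$. It is invariant under the cocycle $\pi(C)$, which is generated by the real-analytic function $d\pi(\Phi)$.

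The norms of $\pi(C)^{\pm1}$ are bounded by a constant times a power of $\|C\|\|C^{-1}\|$, so all exponents of $\pi(C)$ vanish. By Theorem \ref{thm3}, $q$ is a constant line preserved by every $d\pi(\Phi(x))$. Hence $\Phi$ takes values, modulo scalars, in the Lie algebra of a fixed conjugate of $H$. Irreducibility forces $H$ to be compact, and this gives the required inner product.
\end{proof}

\noindent{\bf Schr\"odinger operators.}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $f$ take values in real symmetric matrices; this includes the scalar case. The transfer matrices at energy $E$ are generated by
\[
\Phi=\begin{pmatrix}0&\id\\ f-E&0\end{pmatrix}.
\]
Suppose that the top exponent vanishes. Since $\Phi$ is trace-free, all exponents vanish, and Theorem \ref{thm2} applies.

Fix $x,x'\in M$ and put $S=f(x)-f(x')$. Then
\[
N=\Phi(x)-\Phi(x')=\begin{pmatrix}0&0\\ S&0\end{pmatrix},\qquad
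N\Phi(x)=\begin{pmatrix}0&0\\0&S\end{pmatrix}.
\]
In the basis given by Theorem \ref{thm2}, the diagonal blocks of $N$ are normal. They are also nilpotent, since $N^2=0$, so they vanish. Thus $N\Phi(x)$ is strictly block upper triangular in that basis, and hence nilpotent. So the symmetric matrix $S$ is zero. As $x$ and $x'$ were arbitrary, $f$ is constant, contrary to the hypothesis.
\end{proof}

\begin{Remark}\label{sharp}
Let $\psi>0$ be a nonconstant real-analytic function on $M$, and put $f=X^2\psi/\psi$. This is a nonconstant real-analytic function on $SM$, quadratic in the velocity. At $E=0$, the equation along any geodesic has the solutions $\psi$ and $\psi\int_0^t\psi^{-2}$. They grow at most linearly, so $L(0)=0$. Theorem \ref{thm1} therefore does not extend to potentials depending on the velocity.
\end{Remark}

\end{document}
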